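\documentclass[12pt]{amsart}

\usepackage{mathpazo}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{fact}[theorem]{Fact}

\newcommand{\N}{\mathbb{N}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\KP}{K(\mathcal{P}(\mathbb{N}))}
\newcommand{\SE}{\mathcal{SE}}
\newcommand{\YM}{\mathfrak{Y}_{\mathcal{M}}}
\newcommand{\fC}{\mathsf{C}}
\newcommand{\fD}{\mathsf{D}}
\newcommand{\fP}{\mathfrak{P}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\age}{age}
\DeclareMathOperator{\var}{var}

\begin{document}

\title[The isomorphism classes of $c_0\oplus X$ and $\ell_1$]{The isomorphism class of $c_0\oplus X$ is never Borel, but that of $\ell_1$ is}
\author{Claude}
\date{Autonomous unpublished manuscript}

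\begin{abstract}
We prove that every separable Banach space containing $c_0$ has a complete analytic isomorphism class, whereas the isomorphism class of $\ell_1$ is Borel. The first result comes from a Bourgain-Delbaen construction over an arbitrary separable space. The second rests on a finiteness theorem for the iterates of $X\mapsto X^{**}/X$ on $\mathcal{L}_1$-spaces.
\end{abstract}
\maketitle

\section{Introduction and the main results}

In \cite{kurka}, O.~Kurka combined a construction of S.~A.~Argyros, I.~Gasparis and P.~Motakis \cite{agm} with a theorem of W.~Hurewicz to prove that the spaces isomorphic to $c_0$ form a complete analytic set (the terminology is recalled in Section~\ref{sec:prelim}). Here we carry out a construction of this kind over an arbitrary separable space and find that the mere presence of a copy of $c_0$ has the same effect. We also show that $\ell_1$ behaves in the opposite way.

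The study of the complexity of isomorphism classes goes back to B.~Bossard \cite{bossard}. These classes are always analytic. They fail to be Borel for Pe\l czy\'nski's universal space, for $L_p$ with $1<p<\infty$, $p\neq2$ (see \cite{bossard}), and for $C(2^{\N})$ (see \cite[(33.26)]{kechris}). G.~Godefroy \cite{godlp} proved that they are Borel for $\ell_p$, $1<p<\infty$. Finer information on Borel classes can be found in \cite{gosr,cddk}.

Besides $c_0$ itself, Kurka treated $c_0\oplus X$ in three cases: $X$ does not contain $c_0$, $X$ has no infinite-dimensional reflexive subspace, or $X$ embeds into a space with an unconditional basis. In each case the isomorphism class is not Borel \cite[Theorem~1.2]{kurka}. He left open whether it can be Borel for some other $X$. By Sobczyk's theorem, the separable spaces of the form $c_0\oplus X$ are exactly those containing $c_0$. So our first result settles the question, and it gives completeness as well.

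\begin{theorem}\label{thmc0}
Let $X$ be a separable Banach space containing an isomorphic copy of $c_0$. Then the isomorphism class of $X$ is complete analytic, and so is its Lipschitz isomorphism class.

More generally, a class of separable Banach spaces is hard analytic whenever it contains all spaces isomorphic to $X$ and no space with the Radon-Nikod\'ym property.
\end{theorem}

This covers, for instance, the space of compact operators on $\ell_2$, the Gurariy space and every isomorphically universal separable space. No approximation property is assumed.

The problem for $\ell_1$ is also recorded in \cite[Section~1]{kurka}, and it is listed as open in the recent paper \cite{smith}. The $\ell_1$-sum of a dense sequence of finite-dimensional spaces has a complete analytic isomorphism class \cite[Section~3]{kurkats}, so one might expect the same of $\ell_1$. This is not the case.

\begin{theorem}\label{thml1}
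The isomorphism class of $\ell_1$ is Borel. So is the class of all spaces isomorphic to a complemented subspace of $L_1=L_1([0,1])$.
\end{theorem}

The reason is the following structural result, in which separability plays no role. We write $\fC X=X^{**}/X$ and $\fC^{k+1}X=\fC(\fC^kX)$.

\begin{theorem}\label{thmfin}
For every $\mathcal{L}_1$-space $X$, there is $k\in\N$ such that $\fC^kX$ is isomorphic to a complemented subspace of some $L_1(\mu)$.
\end{theorem}

Two related questions are not decided here. We do not know whether the isomorphism class of $L_1$ is Borel. By Theorem~\ref{thml1}, it is Borel if $\ell_1$ and $L_1$ are the only infinite-dimensional complemented subspaces of $L_1$ up to isomorphism. Further, \cite[Theorem~1.2]{kurka} also says that the spaces embeddable into $c_0\oplus X$ form a non-Borel class in the three cases above. This is obviously false for universal $X$, and we do not know whether there are other exceptions.

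Let us describe the methods and their origin. Given $X$ and a compact system $\M$ of subsets of $\N$, we build a space $\YM$ which has $X$ as a quotient. If $\M$ has an infinite member, the kernel is isomorphic to $c_0$ and is therefore complemented. Otherwise, the whole of $\YM$ has the Radon-Nikod\'ym property, whatever $X$ is. The scheme is that of J.~Bourgain and F.~Delbaen \cite{bd}, the use of averages with bounded age is from \cite{agm}, and the condition tying the averages to $\M$ is from \cite{kurka}. What we add is that the averaged functionals act on $X$ too, so that $\YM$ is a twisted sum instead of the direct sum used in \cite{kurka}, together with a dentability argument. Given spaces have been built into Bourgain-Delbaen constructions in other ways in \cite{bp,zis}. Recently, K.~Beanland and B.~M.~Braga \cite{bb} found a Borel family of spaces which have the Radon-Nikod\'ym property for well-founded trees and contain a complemented copy of a given $X$ for ill-founded ones. For Theorem~\ref{thmc0}, the space has to be isomorphic to $X$ in the latter case.

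Theorem~\ref{thmfin} is obtained by averaging $k$ operators which are supplied by the decomposition of $L_1(\mu)^{**}$ into its absolutely continuous and singular parts. It reduces Theorem~\ref{thml1} to a sequence of lifting problems for operators defined on $L_1$, and these turn out to be coanalytic. For background on liftings and on resolutions of Banach spaces, see \cite{kp,ccg}.

\section{Preliminaries}\label{sec:prelim}

Banach spaces are real, subspaces are closed, and operators are bounded and linear. We write $X\simeq Y$ for isomorphic spaces and $\kappa_X:X\to X^{**}$ for the canonical embedding. Sobczyk's theorem says that a copy of $c_0$ in a separable space is complemented.

A \emph{slice} of a non-empty bounded set $K\subset Y$ is a set of the form $\{y\in K:g(y)>\sup g(K)-\alpha\}$ with $g\in Y^*$ and $\alpha>0$. The space $Y$ has the \emph{Radon-Nikod\'ym property} (RNP) if and only if every such $K$ has slices of arbitrarily small diameter. A space containing a bi-Lipschitz copy of $c_0$ fails the RNP (see \cite[Chapters~5 and~7]{bl}). The next observation is essentially due to R.~E.~Huff and P.~D.~Morris \cite{hm}.

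\begin{lemma}\label{lemslice}
If a slice of $K$ is covered by finitely many closed balls of radius $\varepsilon>0$, then $K$ has a slice of diameter at most $3\varepsilon$.
\end{lemma}

\begin{proof}
Among all sets $D$ with the same closed convex hull as $K$ and all slices $S$ of $D$, choose a pair for which $S$ is covered by the least number of such balls. Let $B$ be one of these balls. If $D\setminus B$ had the same closed convex hull, then $S\setminus B$ would be a slice of $D\setminus B$, contrary to minimality. By the Hahn-Banach theorem, $B$ therefore contains a slice $\{y\in D:g(y)>s-\alpha\}$, where $s=\sup g(D)=\sup g(K)$.

Let $0<\eta<1$. If a convex combination $y$ of points of $D$ satisfies $g(y)>s-\eta\alpha$, then the points outside this slice have total weight less than $\eta$, so $\dist(y,B)\le\eta\diam D$. Thus $\{y\in K:g(y)>s-\eta\alpha\}$ has diameter at most $2\varepsilon+2\eta\diam D$.
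\end{proof}

By an \emph{$L$-space} we mean a space isometric to some $L_1(\mu)$. If $L$ is an $L$-space, then $L^{**}=\kappa_L(L)\oplus_1L_s$, where $L_s$ is again an $L$-space (see \cite[Example~IV.1.1]{hww}). Let $\pi_L:L^{**}\to L$ be the left inverse of $\kappa_L$ with kernel $L_s$. A separable subspace of $L_1(\mu)$ lies in a separable closed sublattice, and the latter is isomorphic to a complemented subspace of $L_1$. Hence an operator with separable domain which factors through an $L$-space factors through $L_1$.

Let $\fP$ be the class of spaces whose identity factors through an $L$-space, that is, of spaces isomorphic to complemented subspaces of $L$-spaces. Its separable members are the spaces isomorphic to complemented subspaces of $L_1$. Every member of $\fP$ is complemented in its bidual.

A space is an \emph{$\mathcal{L}_1$-space} if, for some $\lambda$, each finite-dimensional subspace is contained in one which is $\lambda$-isomorphic to some $\ell_1^n$. Finite-dimensional spaces are included. We use two classical results, from \cite{lp,lr} and from \cite{ls} (see also \cite[Section~IV.2]{du}).

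\begin{theorem}[Lindenstrauss, Pe\l czy\'nski, Rosenthal]\label{thmlr}
$X$ is an $\mathcal{L}_1$-space if and only if $X^{**}\in\fP$, if and only if $X^*$ is injective.
\end{theorem}

\begin{theorem}[Lewis, Stegall]\label{thmls}
An infinite-dimensional complemented subspace of $L_1$ with the RNP is isomorphic to $\ell_1$.
\end{theorem}

For descriptive set theory we refer to \cite{kechris}. A subset of a standard Borel space is \emph{hard analytic} if every analytic set is its preimage under a Borel mapping, and \emph{complete analytic} if it is moreover analytic. Hard analytic sets are not Borel. By Souslin's theorem, a set which is analytic and coanalytic is Borel. If $\Xi$ is standard Borel, $\mathcal K$ is Polish and a Borel set in $\Xi\times\mathcal K$ has compact sections in $\mathcal K$, then its projection to $\Xi$ is Borel \cite[(18.18)]{kechris}.

We identify $\mathcal{P}(\N)$ with the Cantor space and give the set $\KP$ of its compact subsets the Vietoris topology. The \emph{trace}
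$$\M|n=\{A\cap\{1,\dots,n\}:A\in\M\}$$
is a locally constant function of $\M\in\KP$. The following can be found in \cite[(27.4)]{kechris}.

\begin{theorem}[Hurewicz]\label{thmhur}
The systems $\M\in\KP$ with an infinite member form a complete analytic set.
\end{theorem}

For a separable Banach space $Z$, let $\SE(Z)$ be the set of its subspaces with the \emph{Effros Borel structure}, which is generated by the sets $\{E:E\cap U\ne\emptyset\}$ with $U\subset Z$ open. It is a standard Borel space, and $(z,E)\mapsto\dist(z,E)$ is a Borel function. Classes of separable spaces are regarded as subsets of $\SE=\SE(C([0,1]))$.

\begin{fact}\label{factdst}
{\rm (1)} The relations $X\simeq Y$, $X\oplus Y\simeq L_1$ and $X\simeq L_1/E$, as well as Lipschitz isomorphism of $X$ and $Y$, are analytic. Here each of $X,Y$ ranges over $\SE$ or $\SE(L_1)$, and $E$ ranges over $\SE(L_1)$.

{\rm (2)} In $\SE$ and in $\SE(L_1)$, the infinite-dimensional spaces and the $\mathcal{L}_1$-spaces form Borel sets, and the spaces with the RNP form a coanalytic set.
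\end{fact}

Each relation in (1) asserts the existence of two dense sequences satisfying countably many inequalities between norms, the norm of $L_1/E$ being $\dist(\cdot,E)$; cf.\ \cite[Theorem~2.3]{bossard}. For (2), see \cite{cddk} and \cite[Corollary~3.3]{bossard}.

\begin{lemma}[{\cite[Lemma~2.4]{kurkats}}]\label{lemselect}
Suppose that, for each $\xi$ in a standard Borel space $\Xi$, a Banach space $X_\xi$ is the closed linear span of vectors $x^\xi_1,x^\xi_2,\dots$. If $\Vert\sum_{k\le n}\lambda_kx^\xi_k\Vert$ is a Borel function of $\xi$ for all $n$ and all scalars $\lambda_k$, then some Borel mapping $\mathfrak{S}:\Xi\to\SE$ assigns to each $\xi$ an isometric copy of $X_\xi$.
\end{lemma}

\section{Compact systems of finite sets}

We need a version of Pt\'ak's lemma (cf.\ \cite[Section~3]{kurka}) in which each weight has to be fixed before the corresponding interval is known. The proof follows the idea of repeated averages from \cite{amt}.

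\begin{lemma}\label{lemptak}
Let $V$ be a vector space, $\sigma:V\to\mathbb{R}$ a function, $\delta>0$, and let $F_{p,q}\subset V$ for integers $0\le p<q$. Assume that, for all $g\in V$, $t>0$ and $p\ge0$, there are $q>p$ and $f\in F_{p,q}$ with
\begin{equation}\label{eqstep}
\sigma(g+tf)\ge\sigma(g)+t\delta.
\end{equation}
Let $\M\in\KP$ have only finite members. Then, for all $g\in V$, $t>0$, $m\ge0$ and $\omega>0$, there are
$$m\le p_1<q_1\le p_2<q_2\le\dots\le p_k<q_k,$$
vectors $f_i\in F_{p_i,q_i}$ and positive rationals $a_i$ with sum $1$ such that $b=\sum_{i=1}^ka_if_i$ satisfies $\sigma(g+tb)\ge\sigma(g)+t\delta$ and
$$\forall A\in\M:\quad\sum_{A\cap(p_i,q_i]\ne\emptyset}a_i\le\omega.$$
\end{lemma}

\begin{proof}
As $\M$ is countable and compact, we can use induction on the least ordinal $\beta$ for which the Cantor-Bendixson derivative $\M^{(\beta)}$ is empty. If $\M=\emptyset$, the assumption gives the result with $k=1$. Otherwise, $\beta=\alpha+1$ and $\M^{(\alpha)}$ is finite. Choose $m_0\ge m$ such that all members of $\M^{(\alpha)}$ lie in $\{1,\dots,m_0\}$, and an integer $l\ge2/\omega$.

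We define $b_j$ and $m_j$ for $j=1,\dots,l$ recursively. The compact system
$$\M_j=\{A\in\M:A\cap(m_0,m_{j-1}]\ne\emptyset\}$$
is disjoint from $\M^{(\alpha)}$, so $\M_j^{(\alpha)}=\emptyset$. Apply the induction hypothesis to $\M_j$, with $g+\frac tl\sum_{i<j}b_i$, $t/l$, $m_{j-1}$ and $\omega/2$ in place of $g$, $t$, $m$ and $\omega$. Let $b_j$ be the resulting combination and $m_j$ the right end of its last interval.

Put $b=\frac1l\sum_jb_j$. Adding up the $l$ inequalities gives $\sigma(g+tb)\ge\sigma(g)+t\delta$. Suppose that $A\in\M$ meets $(m_0,m_l]$, and let $j$ be the first index for which it meets $(m_{j-1},m_j]$. Then $A\in\M_i$ for every $i>j$. So the intervals met by $A$ have total weight at most $1/l+\omega/2\le\omega$ in $b$.
\end{proof}

\section{A Bourgain-Delbaen construction over a given space}\label{sec:bd}

Fix a separable Banach space $X$ and finite-dimensional subspaces $\{0\}=X_0\subset X_1\subset\dots$ with dense union. Put $N=22$. For $\M\in\KP$, the following objects will be constructed recursively:
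\begin{itemize}
\item disjoint non-empty finite sets $\Delta_1,\Delta_2,\dots$; we put $\Gamma_0=\emptyset$, $\Gamma_n=\Delta_1\cup\dots\cup\Delta_n$, and $\rank(\gamma)=n$ for $\gamma\in\Delta_n$;
\item the spaces $Z_n=X\oplus_\infty\ell_\infty(\Gamma_n)$, with coordinate functionals $e^*_\gamma(x,u)=u(\gamma)$ and restriction operators $r_n:Z_q\to Z_n$, $q\ge n$; a functional $f\in Z_n^*$ is identified with $f\circ r_n$;
\item for $\gamma\in\Delta_{n+1}$, a number $\age(\gamma)\in\{1,\dots,N\}$ and a functional $c^*_\gamma\in Z_n^*$; we put $d^*_\gamma=e^*_\gamma-c^*_\gamma$;
\item for $0\le p\le q$, the finite-dimensional space
$$Y_p^q=\{(x,u)\in Z_q:x\in X_p,\ d^*_\gamma(x,u)=0\text{ for }\gamma\in\Gamma_q\setminus\Gamma_p\};$$
\item for $0\le p<q$, a non-empty finite set $F_{p,q}$ of functionals from the unit ball of $Z_q^*$ which vanish on $Y^q_p$ and satisfy
\begin{equation}\label{eqnorming}
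\max_{f\in F_{p,q}}f(z)\ge\tfrac12\dist(z,Y_p^q),\qquad z\in Y_q^q.
\end{equation}
\end{itemize}
The sets $F_{p,q}$ exist by the Hahn-Banach theorem and the compactness of the unit sphere of $Y_q^q/Y_p^q$.

Suppose that everything is defined up to rank $n\ge0$. For $0\le m\le n$, an \emph{$(m,n)$-average} is a functional $b=\sum_{i=1}^ka_if_i\in Z_n^*$, where $k\ge0$,
$$m\le p_1<q_1\le\dots\le p_k<q_k\le n,\qquad f_i\in F_{p_i,q_i},$$
and the $a_i$ are positive integer multiples of $1/n!$ such that
\begin{equation}\label{eqthin}
\sum_{i=1}^ka_i\le1\qquad\text{and}\qquad\forall A\in\M:\sum_{A\cap(p_i,q_i]\ne\emptyset}a_i\le\frac1N.
\end{equation}
There are finitely many such averages, and $0$ is one of them. We use an extra symbol $o$ with $\rank(o)=\age(o)=0$ and $e^*_o=0$. Let $\Delta_{n+1}$ consist of all triples $\gamma=(n+1,\xi,b)$ such that $\xi\in\Gamma_n\cup\{o\}$, $\age(\xi)<N$ and $b$ is a $(\rank(\xi),n)$-average. For such a triple, put
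$$\age(\gamma)=\age(\xi)+1,\qquad c^*_\gamma=e^*_\xi+\tfrac12b.$$
We choose the same $F_{p,q}$ for all systems with the same trace $\M|q$. By induction, this is possible, and all objects up to rank $q$ depend only on $\M|q$.

Finally, let $\Gamma=\bigcup_n\Gamma_n$ and $Z=X\oplus_\infty\ell_\infty(\Gamma)$. The restrictions $r_n$, and hence all the functionals above, act on $Z$ as well. Define
$$Y_p=\{(x,u)\in Z:x\in X_p,\ d^*_\gamma(x,u)=0\text{ for }\gamma\in\Gamma\setminus\Gamma_p\}.$$
These spaces increase with $p$, and we let $\YM$ be the closure of their union. Every $f\in F_{p,q}$ vanishes on $Y_p$ and on $\ker r_q$. For $\gamma=(n+1,\xi,b)$, the functional $d^*_\gamma$ vanishes on $Y_n$ and on $\ker r_{n+1}$, and
\begin{equation}\label{eqeval}
e^*_\gamma=e^*_\xi+\tfrac12b+d^*_\gamma,\qquad\Vert d^*_\gamma\Vert\le\tfrac52.
\end{equation}

\begin{claim}\label{clext}
The operator $r_p$ maps $Y_p$ bijectively onto $Y_p^p=X_p\oplus_\infty\ell_\infty(\Gamma_p)$, and its inverse $i_p$ has norm at most $2$. Moreover, $i_q(Y_p^q)=Y_p$ for $p\le q$.
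\end{claim}

\begin{proof}
Let $z_p\in Y^p_p$ have norm at most $1$. For each $n\ge p$, the equations $e^*_\gamma=c^*_\gamma$ determine a unique extension $z_n\in Y_p^n$. We check by induction that $\Vert z_n\Vert\le2$. Let $n\ge p$ and $\gamma=(n+1,\xi,b)$. If $\rank(\xi)\le p$, then
$$|c^*_\gamma(z_n)|\le1+\tfrac12\Vert z_n\Vert\le2.$$
If $\rank(\xi)>p$, then each $f_i$ occurring in $b$ vanishes at $z_n$, because $r_{q_i}z_n\in Y_p^{q_i}\subset Y_{p_i}^{q_i}$. So $|c^*_\gamma(z_n)|=|e^*_\xi(z_n)|\le2$. This proves the first assertion, and the second follows from the definitions.
\end{proof}

Let $Q:\YM\to X$ be given by $Q(x,u)=x$, and put $W=\ker Q$ and $W_p=W\cap Y_p$.

\begin{claim}\label{clquot}
The operator $Q$ is surjective, and $\bigcup_pW_p$ is dense in $W$.
\end{claim}

\begin{proof}
For $x\in X_p$, we have $Qi_p(x,0)=x$ and $\Vert i_p(x,0)\Vert\le2\Vert x\Vert$. So the closure of the image of the ball of radius $2$ contains the unit ball of $X$, and $Q$ is onto. If $w\in W$, $y\in Y_p$ and $\Vert w-y\Vert<\varepsilon$, then $\Vert Qy\Vert<\varepsilon$, and the vector $y-i_p(Qy,0)\in W_p$ is within $3\varepsilon$ of $w$.
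\end{proof}

\begin{claim}[{cf.\ \cite[Claim~4.3]{kurka}}]\label{clc0}
If $\M$ has an infinite member, then $W\simeq c_0$.
\end{claim}

\begin{proof}
Let $A=\{n_1<n_2<\dots\}\in\M$ and $n_0=0$. By Claim~\ref{clext}, the space $G_j=W_{n_j}\cap\ker r_{n_{j-1}}$ is $2$-isomorphic to $\ell_\infty(\Gamma_{n_j}\setminus\Gamma_{n_{j-1}})\neq\{0\}$, and $W_{n_l}=G_1+\dots+G_l$. By Claim~\ref{clquot}, it suffices to prove that
$$\tfrac14\max_j\Vert u_j\Vert\le\Vert u\Vert\le6N\max_j\Vert u_j\Vert$$
for every finite sum $u=\sum_ju_j$ with $u_j\in G_j$. The left inequality holds since $i_{n_j}r_{n_j}u=u_1+\dots+u_j$.

For the right one, assume that $\max_j\Vert u_j\Vert\le1$. If $n_{j-1}\le p<q\le n_j$, then a functional vanishing on $Y_p$ and on $\ker r_q$ vanishes at all $u_i$ with $i\ne j$. Hence $|d^*_\gamma(u)|\le5/2$ for every $\gamma$, and $|f(u)|\le1$ whenever $f\in F_{p,q}$ and $A\cap(p,q]=\emptyset$. By \eqref{eqthin}, every average $b$ satisfies $|b(u)|\le1+\Vert u\Vert/N$. Applying \eqref{eqeval} at most $N$ times, we get
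$$|e^*_\gamma(u)|\le N\Big(\frac52+\frac12+\frac{\Vert u\Vert}{2N}\Big)=3N+\frac12\Vert u\Vert.$$
As $Qu=0$, the supremum of the left side over $\gamma$ is $\Vert u\Vert$. Thus $\Vert u\Vert\le6N$.
\end{proof}

\begin{claim}\label{clrnp}
If $\M$ has only finite members, then $\YM$ has the RNP.
\end{claim}

\begin{proof}
Let $K\subset\YM$ be non-empty and bounded, and put
$$\rho=\inf\Big\{\sup_{y\in S}\dist(y,Y_m):S\text{ is a slice of }K,\ m\ge0\Big\}.$$
The spaces $Y_m$ are finite-dimensional. So if $\rho=0$, then Lemma~\ref{lemslice} provides slices of arbitrarily small diameter. Assume that $\rho>0$, and write $\sigma(g)=\sup g(K)$ for $g\in Z^*$.

We first verify \eqref{eqstep} with $\delta=\rho/5$. Let $g$, $t$ and $p$ be given, and put $\eta=\rho/50$. There is $y\in K$ with $g(y)>\sigma(g)-t\eta$ and $\dist(y,Y_p)>\rho-\eta$. Choose $q>p$ and $y'\in Y_q$ with $\Vert y-y'\Vert<\eta$. By Claim~\ref{clext},
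$$\dist(r_qy',Y^q_p)\ge\tfrac12\dist(y',Y_p)\ge\tfrac12(\rho-2\eta).$$
So \eqref{eqnorming} gives $f\in F_{p,q}$ with $f(y')\ge(\rho-2\eta)/4$, and
$$\sigma(g+tf)\ge g(y)+tf(y)\ge\sigma(g)+t\Big(\frac\rho4-\frac{5\eta}2\Big)=\sigma(g)+\frac{t\rho}5.$$

Now choose a slice $S=\{y\in K:g(y)>\sigma(g)-\alpha\}$ and $m\geq0$ such that $\rho':=\sup_{y\in S}\dist(y,Y_m)<2\rho$. Multiplying $g$ and $\alpha$ by a constant, we may assume that $\alpha\ge\sup_{y\in K}\Vert y\Vert$. We construct $\gamma_0=o$ and $\gamma_1,\dots,\gamma_N\in\Gamma$ such that
\begin{equation}\label{eqchain}
\age(\gamma_j)=j,\qquad e^*_{\gamma_j}|_{Y_m}=0,\qquad\sigma(g+e^*_{\gamma_j})\ge\sigma(g)+\frac{j\rho}{11}.
\end{equation}
Let $\gamma_j$ be given, where $j<N$. Apply Lemma~\ref{lemptak} to $g+e^*_{\gamma_j}$ with $t=1/2$, $\omega=1/N$ and starting point $m'=\max\{m,\rank(\gamma_j)\}$. We obtain a functional $b$ which is an $(m',n)$-average for all large $n$, and for which $h=g+e^*_{\gamma_j}+\frac12b$ satisfies
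$$\sigma(h)\ge\sigma(g+e^*_{\gamma_j})+\frac\rho{10}.$$
Fix $y\in K$ with $h(y)>\sigma(g+e^*_{\gamma_j})+\rho/11$. For large $n$, the triple $\gamma=(n+1,\gamma_j,b)$ belongs to $\Gamma$. By \eqref{eqeval}, the functional $e^*_\gamma$ vanishes on $Y_m$, and
$$\sigma(g+e^*_\gamma)\ge h(y)+d^*_\gamma(y)\ge h(y)-\tfrac52\dist(y,Y_n).$$
Since $\dist(y,Y_n)\to0$, a sufficiently large $n$ gives the required $\gamma_{j+1}=\gamma$.

The functional $e^*_{\gamma_N}$ has norm at most $1$ and vanishes on $Y_m$. Therefore $g+e^*_{\gamma_N}$ is at most $\sigma(g)+\rho'$ on $S$. By the choice of $\alpha$, it is at most $\sigma(g)$ on $K\setminus S$. Hence $\sigma(g+e^*_{\gamma_N})<\sigma(g)+2\rho$, which contradicts \eqref{eqchain} because $N=22$.
\end{proof}

\begin{proposition}\label{propY}
{\rm (1)} If $\M$ has an infinite member, then $\YM\simeq c_0\oplus X$.

{\rm (2)} If $\M$ has only finite members, then $\YM$ has the RNP.
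\end{proposition}

\begin{proof}
In case (1), $W\simeq c_0$ is complemented by Sobczyk's theorem, and $\YM/W\simeq X$ by Claim~\ref{clquot}. Part (2) is Claim~\ref{clrnp}.
\end{proof}

\section{Resolutions of $\mathcal{L}_1$-spaces}\label{sec:res}

Let $q_X:X^{**}\to\fC X$ be the quotient map. An operator $U:X\to Y$ induces an operator $\fC U:\fC X\to\fC Y$ by $(\fC U)q_X=q_YU^{**}$. The assignment $U\mapsto\fC U$ is linear, preserves compositions and identities, and does not increase norms.

If $L$ is an $L$-space, then so is $\fC L$. Indeed, the formula $s_Lq_L=I-\kappa_L\pi_L$ defines an isometry $s_L$ of $\fC L$ onto $L_s$, and $q_Ls_L=I$. For an operator $U:L\to M$ between $L$-spaces, we put
$$\fD U=\pi_MU^{**}s_L:\fC L\to M.$$
Since $\fC U=q_MU^{**}s_L$, the $\ell_1$-decomposition of $M^{**}$ gives
\begin{equation}\label{eqsplit}
\Vert(\fC U)\xi\Vert+\Vert(\fD U)\xi\Vert=\Vert U^{**}s_L\xi\Vert,\qquad\xi\in\fC L.
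\end{equation}

\begin{claim}\label{clsum}
If $U:L\to M$ is an operator between $L$-spaces, $k\ge0$ and $\xi\in\fC^kL$, then
$$\Vert(\fC^kU)\xi\Vert+\sum_{j=1}^k\Vert(\fC^{k-j}\fD\fC^{j-1}U)\xi\Vert\le\Vert U\Vert\Vert\xi\Vert.$$
\end{claim}

\begin{proof}
This is trivial for $k=0$. Assume it for $k$, and denote the operators on the left by $U_0=\fC^kU,U_1,\dots,U_k$. Together they form an operator of norm at most $\Vert U\Vert$ from $\fC^kL$ into a finite $\ell_1$-sum. Passing to its second adjoint and using \eqref{eqsplit}, we get
$$\sum_{j=0}^k\big(\Vert(\fC U_j)\xi\Vert+\Vert(\fD U_j)\xi\Vert\big)\le\Vert U\Vert\Vert\xi\Vert,\qquad\xi\in\fC^{k+1}L.$$
Discarding the terms $\fD U_j$ with $j\ge1$ leaves the assertion for $k+1$.
\end{proof}

By a \emph{factorization} for a Banach space $E$ we mean a pair of operators $J:E\to L$ and $P:L\to E^{**}$ such that $L$ is an $L$-space and $PJ=\kappa_E$. Every $\mathcal{L}_1$-space has one by Theorem~\ref{thmlr}. In a factorization, $J$ is an isomorphic embedding, and the operator $\widetilde P=(\kappa_{E^*})^*P^{**}:L^{**}\to E^{**}$ satisfies
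\begin{equation}\label{eqtilde}
\widetilde P\kappa_L=P,\qquad\widetilde PJ^{**}=I.
\end{equation}
We call
$$T=(\fC J)\,q_EP:L\to\fC L$$
the \emph{singular part} of the factorization. Note that $TJ=0$ and $\Vert T\Vert\le\Vert J\Vert\Vert P\Vert$.

\begin{claim}\label{clshift}
If $(J,P)$ is a factorization for $E$ with singular part $T$, then $\fC E$ has a factorization $(\fC J,P')$ with singular part $-\fC T$.
\end{claim}

\begin{proof}
Put $R=q_EP:L\to\fC E$, so that $RJ=0$ and $T=(\fC J)R$. The operators $\kappa_{\fC E}q_E\widetilde P$ and $R^{**}$ agree on $\kappa_L(L)$. Hence there is an operator $P':\fC L\to(\fC E)^{**}$ with
$$P'q_L=\kappa_{\fC E}q_E\widetilde P-R^{**}.$$
By \eqref{eqtilde},
$$P'(\fC J)q_E=P'q_LJ^{**}=\kappa_{\fC E}q_E-(RJ)^{**}=\kappa_{\fC E}q_E,$$
so $(\fC J,P')$ is a factorization. Moreover, $q_{\fC E}P'q_L=-q_{\fC E}R^{**}=-(\fC R)q_L$. The singular part is therefore $-(\fC^2J)(\fC R)=-\fC T$.
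\end{proof}

\begin{claim}\label{clident}
If $(J,P)$ is a factorization for $E$ with singular part $T$, then there is an operator $\Theta$ on $\fC E$ which factors through an $L$-space and satisfies
$$-(\fD T)(\fC J)=(\fC J)(I-\Theta).$$
\end{claim}

\begin{proof}
Let $H=\pi_LJ^{**}:E^{**}\to L$. Since $H\kappa_E=J$, the operator $I-PH$ vanishes on $\kappa_E(E)$. So $I-PH=Vq_E$ for an operator $V:\fC E\to E^{**}$. The operator $\Theta=q_EV$ factors through $E^{**}$, and thus through $L^{**}$ by \eqref{eqtilde}. Using $TJ=0$, we compute
\begin{align*}
-(\fD T)(\fC J)q_E&=-\pi_{\fC L}T^{**}s_Lq_LJ^{**}=-\pi_{\fC L}T^{**}(J^{**}-\kappa_LH)\\
&=TH=(\fC J)q_EPH=(\fC J)(I-\Theta)q_E.\qedhere
\end{align*}
\end{proof}

\begin{proposition}\label{propfin}
If $(J,P)$ is a factorization for $E$ and $k>\Vert J\Vert\Vert P\Vert$ is an integer, then $\fC^kE\in\fP$.
\end{proposition}

\begin{proof}
Let $T$ be the singular part and let $1\le j\le k$. By repeated use of Claim~\ref{clshift}, the space $\fC^{j-1}E$ has a factorization with first operator $\fC^{j-1}J$ and singular part $(-1)^{j-1}\fC^{j-1}T$. Claim~\ref{clident} gives an operator $\Theta_j$ on $\fC^jE$, factoring through an $L$-space, such that
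$$(-1)^j(\fD\fC^{j-1}T)(\fC^jJ)=(\fC^jJ)(I-\Theta_j).$$
Apply $\fC^{k-j}$ to this identity and take the mean over $j$. The result is
$$S\,(\fC^kJ)=(\fC^kJ)(I-\Theta),$$
where
$$S=\frac1k\sum_{j=1}^k(-1)^j\,\fC^{k-j}\fD\fC^{j-1}T,\qquad\Theta=\frac1k\sum_{j=1}^k\fC^{k-j}\Theta_j.$$
By Claim~\ref{clsum}, $\Vert S\Vert\le\Vert T\Vert/k<1$. By Claim~\ref{clshift}, $\fC^kJ$ is an isomorphic embedding. So $I-\Theta$ has norm less than $1$ with respect to the equivalent norm $\xi\mapsto\Vert(\fC^kJ)\xi\Vert$ on $\fC^kE$, and $\Theta$ is invertible.

The class of $L$-spaces is stable under $\fC$ and finite $\ell_1$-sums, so $\Theta$ factors through an $L$-space. Hence so does $I=\Theta^{-1}\Theta$.
\end{proof}

The spaces $\fC^kE$ are too large for descriptive set theory, and we now replace them with separable ones. The next claim is standard. Part (1) is a case of Lindenstrauss' lifting principle (see \cite{kp}), and part (2) is a form of Schanuel's lemma.

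\begin{claim}\label{clschanuel}
Let $E$ be a subspace of $L_1$ such that $L_1/E$ is an $\mathcal{L}_1$-space.

{\rm (1)} If $E\in\fP$, then $E$ is complemented in $L_1$.

{\rm (2)} The identity of $L_1/E$ factors through $\fC E\oplus L_1$.
\end{claim}

\begin{proof}
Let $J:E\to L_1$ be the inclusion and $Q:L_1\to L_1/E$ the quotient map. By Theorem~\ref{thmlr}, $E^\perp$ is complemented in $L_1^*$. So $J^*$ has a right inverse $G$, and $P=G^*\kappa_{L_1}$ satisfies $PJ=\kappa_E$. Composing $P$ with a left inverse of $\kappa_E$ proves (1).

For (2), let $H=\pi_{L_1}J^{**}$. The operators $q_EP$ and $I-HP$ vanish on $E$, and $QH$ vanishes on $\kappa_E(E)$. So there are operators $A:L_1/E\to\fC E$, $V:L_1/E\to L_1$ and $B:\fC E\to L_1/E$ with
$$q_EP=AQ,\qquad I-HP=VQ,\qquad QH=Bq_E.$$
Then $(BA+QV)Q=QHP+Q(I-HP)=Q$, that is, $BA+QV=I$.
\end{proof}

A \emph{resolution} of a space $X$ is a sequence $E_0,E_1,\dots$ of subspaces of $L_1$, all of them $\mathcal{L}_1$-spaces, such that $E_0\simeq X$ and $E_{n+1}\simeq L_1/E_n$ for every $n$. We say that a subspace $E\subset L_1$ \emph{admits liftings} if every operator $u:L_1\to L_1/E$ is of the form $Qv$, where $v$ is an operator on $L_1$ and $Q$ is the quotient map.

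\begin{proposition}\label{propres}
Every separable $\mathcal{L}_1$-space $X$ has a resolution. If $(E_n)$ is any resolution of $X$, then $X\in\fP$ if and only if every $E_n$ admits liftings.
\end{proposition}

\begin{proof}
Being separable, $X$ has a factorization $(J,P)$ with $L=L_1$. Put $E_0=J(X)$. By \eqref{eqtilde}, $E_0^{\perp\perp}=J^{**}(X^{**})$ is complemented in $L_1^{**}$. So $(L_1/E_0)^{**}\in\fP$, and $L_1/E_0$ is a separable $\mathcal{L}_1$-space. Repeating this step produces a resolution.

Now let $(E_n)$ be any resolution. If $E_n\in\fP$, then $E_n$ is complemented by Claim~\ref{clschanuel}(1), so it admits liftings and $E_{n+1}\in\fP$. This proves one implication.

For the converse, we check by induction that the identity of $E_n$ factors through $\fC^nX\oplus M_n$ for some $L$-space $M_n$. This is clear for $n=0$. If it holds for $n$, then the identity of $\fC E_n$ factors through $\fC^{n+1}X\oplus\fC M_n$, and Claim~\ref{clschanuel}(2) gives it for $n+1$. By Proposition~\ref{propfin}, it follows that $E_k\in\fP$ for some $k$.

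Suppose that $E_{n+1}\in\fP$ and that $E_n$ admits liftings. The identity of $L_1/E_n$ can be written as $uw$ with $w:L_1/E_n\to L_1$ and $u:L_1\to L_1/E_n$. If $u=Qv$, then $vw$ is a right inverse of $Q$. So $E_n$ is complemented in $L_1$, and $E_n\in\fP$. Descending from $k$ to $0$, we obtain $X\in\fP$.
\end{proof}

\section{Conclusion}

Two questions of measurability remain, one for each of the preceding two sections.

\begin{lemma}\label{lemborel}
For every separable $X$, there is a Borel mapping $\mathfrak{S}:\KP\to\SE$ which assigns to each $\M$ an isometric copy of $\YM$.
\end{lemma}

\begin{proof}
For each $p$, choose a sequence $(z_{p,j})_{j\in\N}$ which spans $Y_p^p$ and depends only on $\M|p$. The vectors $i_pz_{p,j}$ have dense linear span in $\YM$. Let $y_\M$ be a finite linear combination of them with coefficients independent of $\M$. Then $\Vert y_\M\Vert=\lim_q\Vert r_qy_\M\Vert$. Once $q$ exceeds all the indices $p$ involved, $\Vert r_qy_\M\Vert$ depends only on $\M|q$, so it is continuous in $\M$. Thus Lemma~\ref{lemselect} applies.
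\end{proof}

\begin{lemma}\label{lemlift}
The subspaces which admit liftings form a coanalytic subset of $\SE(L_1)$.
\end{lemma}

\begin{proof}
Let $\mathcal{D}_n$ be the set of dyadic subintervals of $[0,1)$ of length $2^{-n}$, and let $\mathcal{D}=\bigcup_{n\ge0}\mathcal{D}_n$. Denote the halves of $I\in\mathcal{D}$ by $I'$ and $I''$. Through $z_I=u\mathbf{1}_I$, the operators $u$ of norm at most $c$ from $L_1$ into a Banach space correspond to the systems $(z_I)_{I\in\mathcal{D}}$ with $z_I=z_{I'}+z_{I''}$ and $\Vert z_I\Vert\le c|I|$. Put
$$\var u=\sup_n\sum_{I\in\mathcal{D}_n}\Vert u\mathbf{1}_I\Vert.$$
The functions $\sum_{I\in\mathcal{D}_n}2^n\Vert u\mathbf{1}_I\Vert\mathbf{1}_I$ form a uniformly bounded submartingale. Its limit $g_u\geq0$ satisfies $\Vert u\mathbf{1}_I\Vert\le\int_Ig_u$, and so
\begin{equation}\label{eqvar}
\int g_u=\var u,\qquad\Vert uf\Vert\le\int|f|\,g_u\quad(f\in L_1).
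\end{equation}

For $m\in\N$, the set $B_m=\{f\in L_1:|f|\le m\text{ a.e.}\}$ is compact and metrizable in the weak topology, and its weak and norm Borel sets coincide. For $c\in\N$, let $\mathcal{K}_{c,m}$ be the set of operators $v$ on $L_1$ with $\Vert v\Vert\le c$ and $v\mathbf{1}_I\in B_m$ for all $I\in\mathcal{D}$. By the correspondence above, it is a closed subset of $B_m^{\mathcal{D}}$, hence a compact metrizable space. We claim that $E$ admits liftings if and only if the following holds:
\begin{itemize}
\item[($*$)] there is $c\in\N$ such that, for every $u:L_1\to L_1/E$ with $\Vert u\Vert\le1$ and every $l\in\N$, there are $m\in\N$ and $v\in\mathcal{K}_{c,m}$ with $\var(u-Qv)\le1/l$.
\end{itemize}

Let $E$ admit liftings. By the open mapping theorem, there is $c\in\N$ such that every $u$ with $\Vert u\Vert\le1$ equals $Qw$ for some $w$ with $\Vert w\Vert\le c$. The functions $\sum_{I\in\mathcal{D}_n}|w\mathbf{1}_I|$ increase to a function $h$ with $\int h\le c$. The operator $vf=\mathbf{1}_{\{h\le m\}}\cdot wf$ belongs to $\mathcal{K}_{c,m}$, and
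$$\var(u-Qv)\le\var(w-v)\le\int_{\{h>m\}}h.$$
The right side tends to $0$ as $m\to\infty$, which proves ($*$).

Conversely, assume ($*$) and let $\Vert u\Vert\le1$. Choose operators $v_l$ with $\Vert v_l\Vert\le c$ and $\var(u-Qv_l)\le1/l$. By \eqref{eqvar}, the set where $g_{u-Qv_l}\le1/2$ has measure at least $1-2/l$. So, up to a null set, $[0,1]$ can be partitioned into measurable sets $A_l$ with $g_{u-Qv_l}\le1/2$ on $A_l$. The operator
$$vf=\sum_lv_l(\mathbf{1}_{A_l}f)$$
has norm at most $c$, and $\Vert u-Qv\Vert\le1/2$ by \eqref{eqvar}. We repeat the argument with $2(u-Qv)$ in place of $u$, and so on. Summing the resulting geometric series gives a lifting of $u$.

It remains to see that ($*$) is coanalytic. The operators $u:L_1\to L_1/E$ with $\Vert u\Vert\le1$ are exactly those given by $u\mathbf{1}_I=Qf_I$, where $\mathbf{f}=(f_I)\in L_1^{\mathcal{D}}$ satisfies
$$\dist(f_I-f_{I'}-f_{I''},E)=0,\qquad\dist(f_I,E)\le|I|\qquad(I\in\mathcal{D}).$$
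These conditions define a Borel set $\mathcal{A}$ of pairs $(E,\mathbf{f})$. For fixed $c,l,m$, the inequalities
$$\sum_{I\in\mathcal{D}_n}\dist(f_I-v\mathbf{1}_I,E)\le\frac1l\qquad(n\ge0)$$
define a Borel set of triples $(E,\mathbf{f},v)\in\SE(L_1)\times L_1^{\mathcal{D}}\times\mathcal{K}_{c,m}$. Its sections in $\mathcal{K}_{c,m}$ are compact, because $\dist(\cdot,E)$ is weakly lower semicontinuous. So its projection $\mathcal{B}_{c,l,m}$ to the first two coordinates is Borel. Now ($*$) reads
$$\exists c\ \forall\mathbf{f}:\quad(E,\mathbf{f})\notin\mathcal{A}\quad\text{or}\quad(E,\mathbf{f})\in\bigcap_l\bigcup_m\mathcal{B}_{c,l,m},$$
and this is a coanalytic condition on $E$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmc0}]
By Sobczyk's theorem and $c_0\simeq c_0\oplus c_0$, we have $X\simeq c_0\oplus X$. Let $\mathcal{C}\subset\SE$ contain all spaces isomorphic to $X$ and no space with the RNP, and let $\mathfrak{S}$ be given by Lemma~\ref{lemborel}. By Proposition~\ref{propY},
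$$\mathfrak{S}(\M)\in\mathcal{C}\quad\Leftrightarrow\quad\M\text{ has an infinite member}.$$
So $\mathcal{C}$ is hard analytic by Theorem~\ref{thmhur}. This applies to the isomorphism class and to the Lipschitz isomorphism class of $X$, since their members contain bi-Lipschitz copies of $c_0$. Both classes are analytic by Fact~\ref{factdst}(1).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thml1}]
The set $\fP\cap\SE$ consists of those $X$ for which $X\oplus Y\simeq L_1$ for some $Y$, so it is analytic. By Proposition~\ref{propres}, a space $X\in\SE$ lies outside $\fP$ if and only if one of the following holds:
\begin{itemize}
\item $X$ is not an $\mathcal{L}_1$-space;
\item there is a resolution $(E_n)$ of $X$ in which some $E_n$ does not admit liftings.
\end{itemize}
By Fact~\ref{factdst} and Lemma~\ref{lemlift}, both conditions are analytic. Souslin's theorem shows that $\fP\cap\SE$ is Borel.

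By Theorem~\ref{thmls}, $X\simeq\ell_1$ if and only if $X$ is infinite-dimensional, belongs to $\fP$ and has the RNP. So the isomorphism class of $\ell_1$ is coanalytic. As it is also analytic, it is Borel.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmfin}]
An $\mathcal{L}_1$-space has a factorization by Theorem~\ref{thmlr}, so Proposition~\ref{propfin} applies.
\end{proof}

\end{document}
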